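\documentclass[a4paper,reqno,11pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[a4paper,scale={0.72,0.74},marginratio={1:1}]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\ind}{\mathsf 1}
\newcommand{\gep}{\varepsilon}
\newcommand{\negl}{O(N^{-\infty})}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\hat}{\widehat}
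\renewcommand{\tilde}{\widetilde}

\title[Graphical partitions and the dominance order]
{The asymptotic number of graphical partitions\\ and of comparable pairs of partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We prove that a uniform partition of an even integer $n$ is the degree sequence of a simple graph with probability asymptotic to $\mathtt C_1 n^{-\theta/2}$, and that two independent uniform partitions of $n$ are comparable in the dominance order with probability asymptotic to $2\mathtt C_2 n^{-\theta}$. Here $\theta\in(0.144,0.177)$ is the persistence exponent of the stationary Gaussian process with correlation $(1+|t|/2)e^{-|t|/2}$. This determines the rates of decay in two problems of Wilf and Macdonald. The proof treats a uniform partition as a bridge subject to a positivity constraint. It combines an absolute continuity relation, obtained from a local limit theorem, with a spectral estimate for the Gaussian process.
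\end{abstract}

\maketitle

\section{Introduction}

Two questions about the typical integer partition were raised around 1980. Macdonald~\cite{Mac} asked for the limit of the probability that two independent uniform partitions of $n$ are \emph{comparable} in the dominance order. Wilf conjectured that a uniform partition of an even integer $n$ is \emph{graphical}, i.e.\ is the degree sequence of a simple graph, with probability tending to zero. Erd\H os and Richmond~\cite{ER} showed that the latter probability is at least of order $n^{-1/2}$, and Rousseau and Ali~\cite{RA} that its upper limit is at most $1/4$. The exact counts of Barnes and Savage~\cite{BS} revealed a very slow decrease.

Pittel~\cite{P1} proved that both probabilities tend to zero, and later~\cite{P2} that they are at most $\exp(-0.11\log n/\log\log n)$. The first polynomial upper bounds are due to Melczer, Michelen and Mukherjee~\cite{MMM}. To our knowledge, the best available estimates for the proportion of graphical partitions are thus
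\[
 c\,n^{-1/2}\;\le\;\frac{g(n)}{p(n)}\;\le\;C\,n^{-0.003},
\]
and in neither problem was an exponent of decay known to exist. When degree sequences are counted by the number of \emph{vertices} rather than of edges, the problem is a different one, and it was solved by Balister, Donderwinkel, Groenland, Johnston and Scott~\cite{BDGJS}.

In this paper we find the asymptotic behavior of both probabilities, with a polynomially small relative error. They are governed by a single exponent, which is the survival rate of a critically damped oscillator driven by white noise and killed at the origin.

Our starting point is the method by which Caravenna and Chaumont~\cite{CC} studied random walk bridges conditioned to stay positive. Once a final piece of a bridge is discarded, what remains has a density with respect to the unpinned process. A local limit theorem for the discarded piece identifies this density, and time reversal takes care of the other endpoint. For partitions, the pinning is the prescription of the size, the discarded piece is the part of the boundary of the diagram close to the diagonal, and time reversal is conjugation. Since we want the probability of a rare event rather than a weak limit, we discard only a vanishing fraction of the boundary, and we have to control all errors relative to that probability.

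The remaining sections are arranged in the following way.
\begin{itemize}
\item Section~\ref{sec:main} contains the statements and an outline of the argument.
\item In section~\ref{sec:prep} both problems are reduced to a positivity constraint on sums of independent variables.
\item In section~\ref{sec:llt} a local limit theorem removes the conditioning on the size.
\item Section~\ref{sec:gauss} deals with the limiting Gaussian process.
\item Section~\ref{sec:proof} completes the proof of the main theorem.
\item The numerical bounds on the exponent are proved in the appendix.
\end{itemize}

\section{The asymptotic formulas}\label{sec:main}

\subsection{Notation}
For a partition $\lambda=(\lambda_1\ge\lambda_2\ge\cdots)$ we denote by $|\lambda|$ its size, by $\lambda'$ its conjugate and by $d(\lambda):=\#\{j:\lambda_j\ge j\}$ the side of its Durfee square. We set $R_\lambda(k):=\lambda_1+\dots+\lambda_k$ and extend $R_\lambda$ to $[0,\infty)$ by linear interpolation. If $|\lambda|=|\mu|$, we say that $\lambda$ \emph{dominates} $\mu$, written $\lambda\succeq\mu$, when $R_\lambda\ge R_\mu$.

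Let $p(n)$ be the number of partitions of $n$, let $g(n)$ be the number of graphical ones, and let $\mathrm{dom}(n)$ be the number of ordered pairs of partitions of $n$ with $\lambda\succeq\mu$.

If $X$ is a continuous centered stationary Gaussian process with correlation function $\rho\ge0$, its \emph{persistence exponent} is
\[
 \theta(\rho):=-\lim_{T\to\infty}\frac1T\log\bbP(X_t\ge0\ \ \forall t\in[0,T]).
\]
By Slepian's inequality~\cite{Sl}, the probability is supermultiplicative in $T$, so that the limit exists, and $\theta(\rho)$ is non-increasing in $\rho$. Throughout the paper
\begin{equation}\label{eq:theta}
 \theta:=\theta(\rho_*),\qquad \rho_*(t):=\Big(1+\frac{|t|}2\Big)e^{-|t|/2}.
\end{equation}

\subsection{The main theorem}

\begin{theorem}\label{th:main}
There are constants $\mathtt C_1,\mathtt C_2\in(0,\infty)$ and $c>0$ such that, as $n\to\infty$,
\begin{align}
 \frac{g(n)}{p(n)}&=\mathtt C_1\,n^{-\theta/2}\,\big(1+O(n^{-c})\big)\qquad(n\text{ even}),\label{eq:main1}\\
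 \frac{\mathrm{dom}(n)}{p(n)^2}&=\mathtt C_2\,n^{-\theta}\,\big(1+O(n^{-c})\big).\label{eq:main2}
\end{align}
\end{theorem}

The number $e^{-\theta}$ is the top eigenvalue of a compact operator, described in section~\ref{sec:gauss}. We have no closed formula for $\theta$, nor for $\mathtt C_1$ and $\mathtt C_2$. The following bounds are proved in Appendix~\ref{ap:theta}.

\begin{proposition}\label{th:bounds}
We have
\[
 0.144<\frac1{4\sqrt3}\;\le\;\theta\;\le\;\frac{20}{13\sqrt3}-\frac{37}{52}<0.177 .
\]
In particular, the exponent $\theta/2$ in \eqref{eq:main1} lies between $0.072$ and $0.089$.
\end{proposition}

Recall that the Kostka number $K_{\lambda\mu}$ is nonzero if and only if $\lambda\succeq\mu$. By the Gale--Ryser theorem, $\lambda$ and $\mu$ are the degree sequences of the two sides of a simple bipartite graph if and only if $\lambda'\succeq\mu$ (for both facts see~\cite[Chapter~I]{Mac}). Together with the Hardy--Ramanujan formula for $p(n)$, this gives the following consequences.

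\begin{corollary}
As $n\to\infty$ through even values,
\[
 g(n)\sim\frac{\mathtt C_1}{4\sqrt3}\;n^{-1-\theta/2}\,e^{\pi\sqrt{2n/3}}.
\]
Two independent uniform partitions of $n$ are comparable with probability asymptotic to $2\mathtt C_2n^{-\theta}$. The probability that they are the degree sequences of a bipartite graph, and the proportion of nonzero entries in the Kostka matrix, are asymptotic to $\mathtt C_2n^{-\theta}$.
\end{corollary}

Let us outline the proof of Theorem~\ref{th:main}. Up to small errors, each of the two properties says that
\[
 \int_t^K \frac{S(s)}{s^2}\,\dd s+(\text{a boundary term})\ge0\qquad\text{for all }t\le K,
\]
where $K$ is of order $\sqrt n$ and $S$ is a walk built from the gaps between consecutive rows or columns. There is one such constraint in Wilf's problem and there are two in Macdonald's, which explains the ratio of the exponents.

After the conditioning on the size is removed, we cut $[0,K]$ at two points $m\ll M$ and replace $S$ by a Brownian motion on $[m,M]$. A spectral gap then factorizes the probability into a power of $M/m$, a function of $m$ and a function of $M/K$. We never have to compute these two functions. The original probability does not depend on where we cut, and this forces both of them to be asymptotic to pure powers.

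\begin{remark}\rm
Several ingredients come from earlier work. Representing a uniform partition by conditioned geometric variables is due to Fristedt~\cite{Fr}. Pittel~\cite{P1,P2} described the longest rows and columns by sums of exponential variables, and a discrete-time version of our Gaussian process is used in~\cite{MMM} to get an upper bound. These papers use the constraint on a vanishing fraction of its range only. Strong approximation and Cameron--Martin shifts were applied to persistence problems by Aurzada and Dereich~\cite{AD}. Denisov and Wachtel~\cite{DW} obtained exact asymptotics for integrated random walks by switching to Brownian motion at an intermediate time.
\end{remark}

\section{Preparatory material}\label{sec:prep}

\subsection{Conventions}
We use as large parameter $N:=\sqrt{6n}/\pi$, and we set
\[
 q:=e^{-1/N},\qquad \tau:=\log2,\qquad K:=\tau N,\qquad L:=\lfloor K-N^{3/4}\rfloor,\qquad \eta:=\tfrac1{100}.
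\]
A quantity is \emph{negligible}, written $\negl$, if it is $O(N^{-k})$ for every $k$. An event is negligible if its probability is. The letters $c,C$ denote positive constants, not necessarily the same at each occurrence, and $\varphi$ is the standard normal density. We will need the two integrals
\begin{equation}\label{eq:integrals}
 \int_0^\tau\frac{s\,\dd s}{e^s-1}=\frac{\pi^2}{12}-\frac{\tau^2}2,\qquad
 \int_0^\tau\varsigma(s)^2\,\dd s=\frac{\pi^2}6-2\tau^2,\quad\text{where }\ \varsigma(s):=\frac{s}{2\sinh(s/2)}.
\end{equation}
The first is Euler's value of $\mathrm{Li}_2(1/2)$, by the substitution $x=1-e^{-s}$. The second follows from it by an integration by parts.

\subsection{Two criteria}
We use the following classical form of the Erd\H os--Gallai theorem, cf.~\cite{RA,BS}. A partition $\lambda$ of an even integer is graphical if and only if
\begin{equation}\label{eq:EG}
 R_{\lambda'}(t)-R_\lambda(t)\ge t\qquad\text{for all }t\in[0,d(\lambda)].
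\end{equation}
(It is usually stated for integer $t$, which is equivalent by linearity.) Dominance can also be read from the rows and columns that meet the Durfee square.

\begin{lemma}\label{th:dom}
Let $|\lambda|=|\mu|=n$. Then $\lambda\succeq\mu$ if and only if $R_\lambda\ge R_\mu$ and $R_{\mu'}\ge R_{\lambda'}$ on $[0,d(\lambda)\wedge d(\mu)]$.
\end{lemma}

\begin{proof}
Conjugation reverses the dominance order, so the conditions are necessary. For the converse we may assume $d:=d(\lambda)\le d(\mu)$, replacing $(\lambda,\mu)$ by $(\mu',\lambda')$ otherwise. Let $k\ge d$ be an integer and let $l:=\lambda_{k+1}\le d$. Counting the cells in the first $k$ rows and in the first $l$ columns gives
\[
 R_\mu(k)+R_{\mu'}(l)\le n+kl=R_\lambda(k)+R_{\lambda'}(l).
\]
Since $R_{\mu'}(l)\ge R_{\lambda'}(l)$, we get $R_\mu(k)\le R_\lambda(k)$.
\end{proof}

\subsection{Random partitions and independent variables}
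Write $(q)_d:=\prod_{i\le d}(1-q^i)$. Let $D$, $(G_i)_{i\ge1}$ and $(G'_i)_{i\ge1}$ be independent, with
\[
 \bbP(D=d)=(q)_\infty\frac{q^{d^2}}{(q)_d^2},\qquad
 \bbP(G_i=k)=\bbP(G_i'=k)=(1-q^i)\,q^{ik}\qquad(d,k\ge0).
\]
Let $\lambda$ be the partition with $d(\lambda)=D$ and
\begin{equation}\label{eq:lambda}
 \lambda_j=D+\sum_{i=j}^DG_i,\qquad \lambda'_j=D+\sum_{i=j}^DG'_i\qquad(1\le j\le D).
\end{equation}
This is the Durfee square decomposition, cf.~\cite[Chapter~2]{And}. We have $|\lambda|=D^2+\sum_{i\le D}i(G_i+G'_i)$, and each partition $\lambda$ occurs with probability $(q)_\infty q^{|\lambda|}$. Hence $\lambda$ is uniform given $|\lambda|=n$. The Hardy--Ramanujan formula and the estimate $(q)_\infty=\sqrt{2\pi N}\,e^{-\pi^2N/6}(1+O(1/N))$, cf.~\cite[Chapter~5]{And}, yield
\begin{equation}\label{eq:HR}
 \bbP(|\lambda|=n)=\big(2\pi^3N^3/3\big)^{-1/2}\big(1+O(1/N)\big).
\end{equation}
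In particular, negligible events remain negligible under this conditioning.

Call an integer $d$ \emph{typical} if $|d-K|\le N^{1/2+\eta}$.

\begin{lemma}\label{th:durfee}
The event that $D$ is not typical is negligible. Uniformly in $d\in\Z$,
\[
 \bbP(D=d)=\frac2{\sqrt N}\Big\{\varphi\Big(\frac{2(d-K)}{\sqrt N}\Big)+O(N^{-1/4})\Big\}.
\]
\end{lemma}

\begin{proof}
The quantity
\[
 \log\frac{\bbP(D=d)}{\bbP(D=d-1)}=\frac1N-2\log(e^{d/N}-1)
\]
decreases in $d$. For typical $d=K+x$ it equals $-4x/N+O(1/N+x^2/N^2)$. By summation, $\bbP(D=d)=c_Ne^{-2x^2/N}(1+O(N^{-1/4}))$ for typical $d$, with $c_N$ independent of $d$. At the two ends of the typical range this is negligible. Beyond them, the probabilities decrease at each step by a factor at most $\exp(-N^{-1/2})$. So the tails are negligible, and $c_N$ is found by normalization.
\end{proof}

Set $\bar G_i:=G_i-\bbE G_i$, and likewise $\bar G_i'$. Define for $s\ge0$
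\begin{equation}\label{eq:Y}
 Y(s):=\sum_{i\le s\wedge L}\frac iN\,\bar G_i,\qquad Y'(s):=\sum_{i\le s\wedge L}\frac iN\,\bar G'_i,\qquad
 A:=\frac{Y(K)+Y'(K)}{\sqrt N}.
\end{equation}
We have $\bbE G_i=1/(e^{i/N}-1)$ and $\Var(iG_i/N)=\varsigma(i/N)^2$. Moreover $G_i$ has the law of $\lfloor NE_i/i\rfloor$, with $E_i$ a standard exponential variable. Thus the summands in \eqref{eq:Y} have uniformly exponential tails, and so do the variables $\bar G_i$ with $i>L$. By Lemma~\ref{th:durfee} and Bernstein's inequality, outside a negligible event
\begin{equation}\label{eq:good}
 D\text{ is typical},\qquad |Y(K)|\le N^{1/2+\eta},\qquad
 \max_{L<k\le K+N^{3/4}}\Big|\sum_{L<i\le k}\bar G_i\Big|\le N^{3/8+\eta},
\end{equation}
and the same bounds hold for $Y'$ and $\bar G'$.

On the event $\{D\ge L\}$ the size decomposes as
\begin{equation}\label{eq:size}
 |\lambda|=N^{3/2}A+w(D)+\Gamma_D,
\end{equation}
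where
\[
 w(d):=d^2+2\sum_{i\le d}i\,\bbE G_i,\qquad \Gamma_d:=\sum_{L<i\le d}i\,(\bar G_i+\bar G'_i).
\]
Compare the sum in $w(d)$ with an integral, and use \eqref{eq:integrals} and $n=\pi^2N^2/6$. This gives
\begin{equation}\label{eq:w}
 w(d)=n+4K(d-K)+O(N^{1+2\eta})\qquad\text{for typical }d.
\end{equation}

\subsection{Reduction to a positivity constraint}\label{sec:red}
Let $\mu$ be an independent copy of $\lambda$. The variables attached to it carry a tilde. We treat the two problems together, by defining an integer $\nu$, walks $S_1,\dots,S_\nu$ and events $\cA,\cB$ as follows.
\begin{itemize}
\item \emph{(Graphical case)} Here $\nu:=1$ and $S_1:=(Y'-Y)/\sqrt2$. The event $\cA$ is \eqref{eq:EG}, and $\cB:=\{|\lambda|=n\}$.
\item \emph{(Dominance case)} Here $\nu:=2$, $S_1:=(Y-\tilde Y)/\sqrt2$ and $S_2:=(\tilde Y'-Y')/\sqrt2$. We set $\cA:=\{\lambda\succeq\mu\}$ and $\cB:=\{|\lambda|=|\mu|=n\}$.
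\end{itemize}
The left hand sides of \eqref{eq:main1} and \eqref{eq:main2} are then equal to $\bbP(\cA\,|\,\cB)$. We define
\begin{equation}\label{eq:I}
 I_j(t):=\int_t^K\frac{S_j(s)}{s^2}\,\dd s+\frac1{\nu K}\sum_{l=1}^\nu S_l(K),\qquad
 \Lambda:=\min_{j\le\nu}\ \inf_{0<t\le K}I_j(t).
\end{equation}

\begin{lemma}\label{th:red}
On $\cB$, and outside a negligible event,
\[
 \{\Lambda\ge N^{-3/5}\}\subseteq\cA\subseteq\{\Lambda\ge-N^{-3/5}\}.
\]
\end{lemma}

\begin{proof}
Assume that \eqref{eq:good} holds for all the sequences involved. For $0<t\le D$, relation \eqref{eq:lambda} gives $R_\lambda(t)/t=D+\sum_{i\le D}G_i\,i/(i\vee t)$. The weights $i/(i\vee t)$ are monotone in $i$ and at most $1$. Summation by parts therefore bounds the contribution of the variables $\bar G_i$ with $i>L$ by $O(N^{3/8+\eta})$. Since $1/(i\vee t)=\int_t^\infty\ind_{\{s\ge i\}}s^{-2}\dd s$, we obtain
\begin{equation}\label{eq:R}
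 \frac{R_\lambda(t)}t=D+\sum_{i\le D}\frac{i\,\bbE G_i}{i\vee t}
 +N\Big(\int_t^K\frac{Y(s)}{s^2}\,\dd s+\frac{Y(K)}K\Big)+O(N^{3/8+\eta}),
\end{equation}
uniformly in $t\in(0,D]$. The same holds for $\lambda'$, $\mu$ and $\mu'$. In the graphical case, this gives for $t\le D$
\begin{equation}\label{eq:redG}
 \frac{R_{\lambda'}(t)-R_\lambda(t)-t}t=\sqrt2\,N I_1(t)+O(N^{3/8+\eta}).
\end{equation}

In the dominance case let $t\le D\wedge\tilde D$. For $i$ between $D$ and $\tilde D$ we have $i\ge t$ and $\bbE G_i=1+O(N^{-1/2+\eta})$. So the first two terms of \eqref{eq:R} contribute $2(D-\tilde D)+O(N^{2\eta})$ to $(R_\lambda(t)-R_\mu(t))/t$. Summation by parts also gives $\Gamma_D=O(N^{11/8+\eta})$. On $\cB$, relations \eqref{eq:size} and \eqref{eq:w} then show that $D-K=-N^{3/2}A/(4K)+O(N^{3/8+\eta})$, and similarly for $\tilde D$. Hence
\[
 2(D-\tilde D)=-\sqrt2\,N\,\frac{S_1(K)-S_2(K)}{2K}+O(N^{3/8+\eta}).
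\]
Substituting into \eqref{eq:R}, we find
\begin{equation}\label{eq:redD}
\begin{split}
 \frac{R_\lambda(t)-R_\mu(t)}t&=\sqrt2\,NI_1(t)+O(N^{3/8+\eta}),\\
 \frac{R_{\mu'}(t)-R_{\lambda'}(t)}t&=\sqrt2\,NI_2(t)+O(N^{3/8+\eta}).
\end{split}
\end{equation}

Finally, $I_j$ varies by $O(N^{-3/4+\eta})$ on $[L,K+N^{3/4}]$. Up to this error, its infimum over $(0,K]$ equals its infimum over $(0,D]$ or over $(0,D\wedge\tilde D]$. As $\frac38+\eta<\frac25$, the claim follows from \eqref{eq:redG}, or from \eqref{eq:redD} and Lemma~\ref{th:dom}.
\end{proof}

\section{A local limit theorem and absolute continuity}\label{sec:llt}

The variable $\Lambda$ only involves the gaps with index at most $L$. The part of the size that it does not see is
\[
 \Sigma:=D^2+\sum_{L<i\le D}i\,(G_i+G'_i).
\]
The fluctuations of $\Sigma$ come mainly from $D$, while the last $N^{3/4}$ or so gaps make its law smooth at the scale of the lattice. Let $n_0:=n-2\sum_{i\le L}i\,\bbE G_i$.

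\begin{proposition}\label{th:llt}
Uniformly in $z\in\Z$,
\[
 \bbP(\Sigma=z)=\frac1{2\tau N^{3/2}}\Big\{\varphi\Big(\frac{z-n_0}{2\tau N^{3/2}}\Big)+O(N^{-1/10})\Big\}.
\]
\end{proposition}

\begin{proof}
Fix a typical $d$ and let $J:=d-L\sim N^{3/4}$. For $L<j\le d$ we have $q^j=\frac12+O(N^{-1/4})$. So the standard deviation of $\Gamma_d$ is
\[
 \sigma_d=\sigma\big(1+O(N^{-1/4+\eta})\big),\qquad\text{where }\ \sigma:=2KN^{3/8}.
\]
For $|u|\le\pi$,
\[
 \big|\bbE e^{\ii u\Gamma_d}\big|=\prod_{L<j\le d}\Big(1+\frac{2q^j(1-\cos ju)}{(1-q^j)^2}\Big)^{-1}
 \le\exp\Big(-c\sum_{L<j\le d}(1-\cos ju)\Big).
\]
If $|u|\le1/N$, the last sum is at least $c\,\sigma_d^2u^2$. If $1/N\le|u|\le\pi$, it is at least
\[
 J-\Big|\frac{\sin(Ju/2)}{\sin(u/2)}\Big|\ge cJ\min\{1,J^2u^2\}\ge cN^{1/4}.
\]
For $|v|\le J^{1/6}$, a Taylor expansion gives $\bbE e^{\ii v\Gamma_d/\sigma_d}=\exp(-v^2/2+O(|v|^3J^{-1/2}))$. Fourier inversion now yields
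\begin{equation}\label{eq:lltGamma}
 \bbP(\Gamma_d=y)=\sigma_d^{-1}\big\{\varphi(y/\sigma_d)+O(N^{-3/8})\big\},
\end{equation}
uniformly for $y$ in the translate of $\Z$ that carries $\Gamma_d$.

On $\{D=d\}$ we have $\Sigma=n_0+w(d)-n+\Gamma_d$. Put $d_*:=K+(z-n_0)/(4K)$. By \eqref{eq:w}, the event $\Sigma=z$ prescribes for $\Gamma_d$ a value equal to $4K(d_*-d)+O(N^{1+2\eta})$. If $|d-d_*|>N^{3/8+\eta}$, this value has negligible probability, by Bernstein's inequality. Non-typical values of $d$ have negligible total weight, and may be included or omitted at will. Therefore \eqref{eq:lltGamma} gives
\[
 \bbP(\Sigma=z)=\sum_{|d-d_*|\le N^{3/8+\eta}}\frac{\bbP(D=d)}\sigma
 \Big\{\varphi\Big(\frac{4K(d-d_*)}\sigma\Big)+O(N^{-1/4+\eta})\Big\}+\negl .
\]
The error terms inside the sum add up to $O(N^{-3/2-1/4+2\eta})$. In the range of summation, Lemma~\ref{th:durfee} gives
\[
 \bbP(D=d)=\frac2{\sqrt N}\Big\{\varphi\Big(\frac{z-n_0}{2\tau N^{3/2}}\Big)+O(N^{-1/8+\eta})\Big\}.
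\]
What remains is the Riemann sum $\sum_d\sigma^{-1}\varphi(4K(d-d_*)/\sigma)=(4K)^{-1}(1+O(N^{-3/8}))$.
\end{proof}

We can now state the absolute continuity relation. Let $\cG$ be the $\sigma$-field generated by all the geometric variables with index at most $L$. Set
\begin{equation}\label{eq:f}
 f(x):=\frac{\pi}{2\sqrt3\,\tau}\,e^{-x^2/(8\tau^2)},\qquad
 \Psi:=\begin{cases}f(A)&\text{in the graphical case},\\ f(A)f(\tilde A)&\text{in the dominance case}.\end{cases}
\end{equation}

\begin{corollary}\label{th:ac}
Uniformly for $E\in\cG$,
\[
 \bbP(E\,|\,\cB)=\bbE(\Psi\,\ind_E)+O(N^{-1/10})\,\bbP(E)+\negl .
\]
\end{corollary}

\begin{proof}
Outside the negligible event $\{D<L\}$, the condition $|\lambda|=n$ is equivalent to $\Sigma=n_0-N^{3/2}A$. The right hand side is an integer and is $\cG$-measurable, while $\Sigma$ is independent of $\cG$. Condition on $\cG$, apply Proposition~\ref{th:llt} and divide by \eqref{eq:HR}. In the dominance case, do so for each of the two partitions.
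\end{proof}

\section{Estimates for the Gaussian process}\label{sec:gauss}

\subsection{The killed semigroup}
Let $W$ be a standard Brownian motion. For $r\in\R$ set
\[
 U_r:=e^{-r/2}W(e^r),\qquad Z_r:=e^{r/2}\int_{e^r}^\infty\frac{\dd W(s)}s,\qquad
 X_r:=U_r+Z_r=e^{r/2}\int_{e^r}^\infty\frac{W(s)}{s^2}\,\dd s .
\]
The process $\zeta:=(U,Z)$ is stationary, and its marginal is the standard Gaussian law $\gamma$ on $\R^2$. For $r\ge0$,
\[
 \bbE(X_0X_r)=e^{r/2}\int_0^\infty\frac{\dd s}{(s\vee1)(s\vee e^r)}=(2+r)e^{-r/2},
\]
so $X$ has the correlation function $\rho_*$ of \eqref{eq:theta}.

The process $\zeta$ is Markov. Indeed, $U_r$ is a function of the increments of $W$ before time $e^r$, and $Z_r$ is a function of those after it. The two families of increments therefore remain independent given $\zeta_r$. Together with $\zeta_r$, they determine respectively the past and the future of $\zeta$.

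Let $\bbH:=\{(u,z):u+z>0\}$. On $L^2(\bbH,\gamma)$, with scalar product $\langle\cdot,\cdot\rangle$, we consider the semigroup of contractions
\[
 P_tF(\xi):=\bbE\big(F(\zeta_t)\,\ind_{\{X\ge0\text{ on }[0,t]\}}\,\big|\,\zeta_0=\xi\big).
\]

\begin{lemma}\label{th:gap}
There are $\kappa>0$ and a.e.\ strictly positive functions $\psi,\psi^*\in L^2(\bbH,\gamma)$ such that, in operator norm,
\[
 \big\|e^{\theta t}P_t-\langle\psi^*,\cdot\,\rangle\,\psi\big\|\le Ce^{-\kappa t}\qquad\text{for all }t\ge0.
\]
\end{lemma}

\begin{proof}
The vector $(\zeta_0,\zeta_1)$ is an invertible linear image of $(U_0,Z_1,\int_1^e\dd W,\int_1^e\dd W/s)$, so it is nondegenerate. After orthogonal changes of variables, its density with respect to $\gamma\otimes\gamma$ is a product of two Mehler kernels with parameters in $[0,1)$. This density is strictly positive and square integrable. The kernel of $P_1$ is obtained by multiplying it by $\bbP(X\ge0\text{ on }[0,1]\,|\,\zeta_0,\zeta_1)$. Thus $P_1$ is a Hilbert--Schmidt operator.

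This conditional probability is positive when $\zeta_0,\zeta_1\in\bbH$. To see it, note that $I(s):=s^{-1/2}X_{\log s}$ satisfies $W(s)=-s^2I'(s)$. The conditioning prescribes $I$ and $I'$ at the points $1$ and $e$, with $I(1),I(e)>0$. For the path $W|_{[1,e]}$ this amounts to fixing $W(1)$, $W(e)$ and $\int_1^eW(s)s^{-2}\dd s$. The support of its conditional law consists of all continuous paths that satisfy these three linear constraints. There is a smooth, strictly positive function $I$ with the prescribed boundary data. The corresponding path $W$ is in the support, and strict positivity of $I$ persists in a uniform neighborhood of it.

We apply Jentzsch's theorem~\cite[Theorem~V.6.6]{Sch} to $P_1$ and to its adjoint. It states that, for a compact integral operator with a.e.\ strictly positive kernel, the spectral radius is a positive eigenvalue, its eigenspace is spanned by an a.e.\ strictly positive function, and all other eigenvalues have smaller modulus. Call the spectral radius $e^{-\theta'}$, and normalize the two eigenfunctions by $\langle\psi^*,\psi\rangle=1$. Since this scalar product is nonzero, the eigenvalue is algebraically simple. This proves the estimate for integer $t$, with $\theta'$ in place of $\theta$.

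As $P_s$ commutes with $P_1$, we have $P_s\psi=c(s)\psi$, with $c(\cdot)$ multiplicative and taking values in $[0,1]$. Hence $c(s)=e^{-\theta's}$, and the estimate extends to real $t$. Applying it to $\langle1,P_t1\rangle$ shows that $\theta'=\theta$.
\end{proof}

\subsection{Decoupling of the two endpoints}
The variables $U_0$, $Z_T$ and the increments of $W$ on $[1,e^T]$ are independent. Conditioning on $U_0=x$ and $Z_T=y$ thus simply means that, for $0\le r\le T$,
\begin{equation}\label{eq:UZ}
 U_r=e^{-r/2}\big(x+W(e^r)-W(1)\big),\qquad Z_r=e^{r/2}\Big(e^{-T/2}y+\int_{e^r}^{e^T}\frac{\dd W(s)}s\Big).
\end{equation}
For $x,a,y,b\in\R$ we define
\[
 \Phi_T(x,a;y,b):=\bbP\big(Z_0\ge a,\ X\ge0\text{ on }[0,T],\ U_T\ge b\ \big|\ U_0=x,\ Z_T=y\big).
\]

\begin{proposition}\label{th:bulk}
There are strictly positive functions $h^-,h^+$ on $\R^2$, non-decreasing in the first variable and non-increasing in the second, such that $h^\pm(x,a)\le C(2+x^2)^\theta$ and
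\begin{equation}\label{eq:bulk}
 \big|e^{\theta T}\Phi_T(x,a;y,b)-h^-(x,a)\,h^+(y,b)\big|\le Ce^{-\kappa T}\big((2+x^2)(2+y^2)\big)^{\theta+\kappa}
\end{equation}
for all $T>0$ and $x,a,y,b\in\R$.
\end{proposition}

\begin{proof}
Let $r:=\log(2+x^2)$ and $r':=\log(2+y^2)$. Denote by $k_x$ the density of the normal law with mean $xe^{-r/2}$ and variance $1-e^{-r}$ with respect to the standard normal law, and define $k_y$ in the same way. By the choice of $r$,
\[
 \int k_x^2\,\varphi=(1-e^{-2r})^{-1/2}\exp\Big(\frac{x^2e^{-r}}{1+e^{-r}}\Big)\le C .
\]
Hence the functions
\begin{align*}
 F^-(u,z)&:=k_x(u)\,\bbP\big(Z_0\ge a,\ X\ge0\text{ on }[0,r]\ \big|\ U_0=x,\ \zeta_r=(u,z)\big),\\
 F^+(u,z)&:=k_y(z)\,\bbP\big(U_{r'}\ge b,\ X\ge0\text{ on }[0,r']\ \big|\ \zeta_0=(u,z),\ Z_{r'}=y\big)
\end{align*}
are bounded in $L^2(\bbH,\gamma)$, uniformly in all the parameters. We set
\[
 h^-(x,a):=e^{\theta r}\langle F^-,\psi\rangle,\qquad h^+(y,b):=e^{\theta r'}\langle\psi^*,F^+\rangle ,
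\]
and the upper bounds on $h^\pm$ follow. If $T<r+r'$, both terms on the left of \eqref{eq:bulk} are at most $Ce^{\theta(r+r')}$, so \eqref{eq:bulk} holds.

Suppose that $T\ge r+r'$. The path of $\zeta$ on $[r,T-r']$ is a function of $U_r$, $Z_{T-r'}$ and the increments of $W$ on $[e^r,e^{T-r'}]$. These three objects are independent, both under the stationary law and under \eqref{eq:UZ}. The law of this path under \eqref{eq:UZ} therefore has density $k_x(U_r)k_y(Z_{T-r'})$ with respect to the stationary one. Given this path, the pieces on $[0,r]$ and on $[T-r',T]$ are independent, and they satisfy their constraints with the probabilities that appear in $F^-$ and $F^+$. Consequently
\[
 \Phi_T(x,a;y,b)=\langle F^-,P_{T-r-r'}F^+\rangle,
\]
and \eqref{eq:bulk} follows from Lemma~\ref{th:gap}.

By \eqref{eq:UZ}, as $z\to+\infty$,
\[
 \int F^-(u,z)\varphi(u)\,\dd u=\bbP\big(Z_0\ge a,\ X\ge0\text{ on }[0,r]\ \big|\ U_0=x,\ Z_r=z\big)\longrightarrow1 .
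\]
Since $F^-$ vanishes a.e.\ outside $\bbH$, it is a nonzero element of $L^2(\bbH,\gamma)$, and so $h^->0$. Letting $u\to+\infty$ shows in the same way that $h^+>0$. Finally, $\Phi_T$ is non-decreasing in $x,y$ and non-increasing in $a,b$, again by \eqref{eq:UZ}. These properties pass to $h^-h^+=\lim_{T\to\infty}e^{\theta T}\Phi_T$.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{sec:proof}

The variables $\Lambda$ and $\Psi$ are defined for every large real $N$, whether or not $\pi^2N^2/6$ is an integer. We prove the following estimate in this generality.

\begin{proposition}\label{th:free}
In either case of \S\ref{sec:red}, let $\Psi^\circ$ stand for $\Psi$ or for the constant $1$. There is $\mathtt C\in(0,\infty)$, depending on these choices, such that uniformly for $|u|\le N^{-3/5}$
\[
 \bbE\big(\Psi^\circ\,\ind_{\{\Lambda\ge u\}}\big)=\mathtt C\,N^{-\nu\theta}\big(1+O(N^{-c})\big).
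\]
\end{proposition}

This implies Theorem~\ref{th:main}. Indeed, apply Corollary~\ref{th:ac} to the events $\{\Lambda\ge\pm N^{-3/5}\}\in\cG$. Proposition~\ref{th:free} with $\Psi^\circ=\Psi$ gives the main term, and with $\Psi^\circ=1$ it bounds the error by $O(N^{-\nu\theta-1/10})$. Lemma~\ref{th:red} then yields $\bbP(\cA\,|\,\cB)=\mathtt CN^{-\nu\theta}(1+O(N^{-c}))$. Since $N=\sqrt{6n}/\pi$, we obtain \eqref{eq:main1} and \eqref{eq:main2}.

It remains to prove Proposition~\ref{th:free}. With $\kappa$ as in Lemma~\ref{th:gap}, fix
\[
 \beta:=\min\Big\{\frac\kappa{10},\frac1{100}\Big\},\qquad \gep:=N^{-\beta/8}.
\]
We choose an integer $m$ and a real number $M=\delta N$, subject only to
\begin{equation}\label{eq:adm}
 N^\beta\le m\le N^{2\beta},\qquad N^{-2\beta}\le\delta\le N^{-\beta}.
\end{equation}
\emph{All the estimates below are uniform over these choices.}

\subsection{Strong approximation}
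Let $(E_i)$ be independent standard exponential variables and let $B$ be an independent Brownian motion. Put $\hat\varsigma(s):=1$ for $s\le M$ and $\hat\varsigma(s):=\varsigma(s/N)$ for $s>M$, and let $v(s):=\int_m^s\hat\varsigma^{\,2}$. We define
\[
 \hat Y(s):=\sum_{i\le s}(E_i-1)\quad(0\le s\le m),\qquad
 \hat Y(s):=\hat Y(m)+B(v(s))\quad(m\le s\le K).
\]

\begin{lemma}\label{th:coupling}
One can couple $Y$ and $\hat Y$ so that, outside a negligible event, $|\hat Y(M)|\le\gep\sqrt N$ and
\[
 |Y(s)-\hat Y(s)|\le\begin{cases}s^2/N&\text{for }0\le s\le m,\\ \gep\sqrt s&\text{for }m\le s\le K.\end{cases}
\]
\end{lemma}

\begin{proof}
The first bound holds because $\hat Y(M)/\sqrt M$ has bounded moments of all orders and $\sqrt M\le N^{-\beta/2}\sqrt N$. For $i\le m$ take $G_i:=\lfloor NE_i/i\rfloor$. Then $|i\bar G_i/N-(E_i-1)|\le i/N$, which gives the bound for $s\le m$.

For the other increments we use Skorokhod's embedding, cf.~\cite[Appendix~I]{HH}. It provides times $0=\mathsf t_m\le\dots\le\mathsf t_L$ such that $Y(k)-Y(m)=B(\mathsf t_k)$. Their increments are independent, with means $\varsigma(k/N)^2$ and with uniformly bounded moments of every order. Since $\varsigma(x)=1+O(x^2)$, for $s\in[m,K]$ we have
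\[
 \big|\bbE\,\mathsf t_{\lfloor s\rfloor\wedge L}-v(s)\big|\le C\big(1+s\delta^2+N^{3/4}\ind_{\{s>L\}}\big)\le CsN^{-\beta}.
\]
The moments of $(\mathsf t_k-\bbE\mathsf t_k)/\sqrt k$ are bounded, and $k\ge N^\beta$. So, outside a negligible event, $|\mathsf t_k-\bbE\mathsf t_k|\le kN^{-\beta/3}$ for all $k$. Then for $s\in[k,k+1)$ both $\mathsf t_{k\wedge L}$ and $v(s)$ lie within $CkN^{-\beta/3}$ of $v(k)$. Outside a negligible event, the oscillation of $B$ on this interval is at most $\gep\sqrt k/2$ for all $k$, because $\beta/8<\beta/6$. The error $m^2/N$ inherited from $[0,m]$ is smaller than $\gep\sqrt m/2$.
\end{proof}

We apply the lemma independently to $Y,Y',\tilde Y,\tilde Y'$, and we form $\hat S_j$ from the approximating processes as in \S\ref{sec:red}. The processes $\hat S_1,\dots,\hat S_\nu$ are independent and have independent increments. Each of them is
\begin{itemize}
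\item on $[0,m]$, a random walk whose step law is symmetric, continuous and free of $N$;
\item on $[m,M]$, a standard Brownian motion;
\item on $[M,K]$, a Brownian motion with variance $\varsigma(s/N)^2\,\dd s$.
\end{itemize}
Let $\Delta_j:=\hat S_j(K)-\hat S_j(M)$ and $\bar\Delta:=\nu^{-1}\sum_j\Delta_j$. For $u\in\R$ we define
\begin{align*}
 \hat I_j(t)&:=\int_t^K\frac{\hat S_j(s)}{s^2}\,\dd s+\frac{\hat S_j(M)+\bar\Delta}K,\\
 \cE(u)&:=\big\{\hat I_j(t)\ge u\,(t\vee m)^{-1/2}\ \text{ for all }j\le\nu,\ 0<t\le K\big\}.
\end{align*}
By Lemma~\ref{th:coupling}, outside a negligible event,
\[
 |I_j(t)-\hat I_j(t)|\le C\big(m/N+\gep(t\vee m)^{-1/2}+\gep N^{-1/2}\big)\le C\gep\,(t\vee m)^{-1/2}.
\]
Also $N^{-3/5}\le\gep K^{-1/2}$. Hence there is $C_0$ such that, outside a negligible event,
\begin{equation}\label{eq:sandwich}
 \cE(C_0\gep)\subseteq\{\Lambda\ge u\}\subseteq\cE(-C_0\gep)\qquad\text{for all }|u|\le N^{-3/5}.
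\end{equation}

Next we approximate the weight. Let $A_*$ be the increment of $(\hat Y+\hat Y')/\sqrt N$ over $[M,K]$, and let $\tilde A_*$ be its analogue for the second partition. By \eqref{eq:integrals}, $A_*$ is centered normal with variance $\pi^2/3-4\tau^2+O(\delta)$. From \eqref{eq:f} we get $\bbE f(A_*)=1+O(\delta)$. Outside a negligible event $|A-A_*|\le C\gep$ and $|A_*|\le\log N$, so that $f(A)=f(A_*)(1+O(\sqrt\gep))$.

In the graphical case, $A_*$ is independent of $\hat S_1$, by orthogonality of the Gaussian increments on $[M,K]$. In the dominance case we write
\[
 f(A_*)f(\tilde A_*)=f\Big(\frac{A_*+\tilde A_*}{\sqrt2}\Big)\,f\Big(\frac{A_*-\tilde A_*}{\sqrt2}\Big).
\]
The argument of the first factor has the law of $A_*$ and is independent of $(\hat S_1,\hat S_2)$, for the same reason. The argument of the second equals $(\Delta_1-\Delta_2)/\sqrt N$. We therefore set
\[
 F:=f\Big(\frac{\Delta_1-\Delta_2}{\sqrt N}\Big)\quad\text{if $\nu=2$ and $\Psi^\circ=\Psi$},\qquad F:=1\quad\text{otherwise}.
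\]
Integrating out the independent factor and using \eqref{eq:sandwich}, we find, up to negligible terms,
\begin{equation}\label{eq:sandwich2}
 (1-C\sqrt\gep)\,\bbE\big(F\ind_{\cE(C_0\gep)}\big)\le\bbE\big(\Psi^\circ\ind_{\{\Lambda\ge u\}}\big)
 \le(1+C\sqrt\gep)\,\bbE\big(F\ind_{\cE(-C_0\gep)}\big).
\end{equation}

\subsection{Moving the barrier}

\begin{lemma}\label{th:CM}
We have $\bbE(F\ind_{\cE(-C_0\gep)})\le(1+C\sqrt\gep)\,\bbE(F\ind_{\cE(C_0\gep)})+\negl$.
\end{lemma}

\begin{proof}
Let $\chi(s):=(\sqrt s-\sqrt m)^+$. Adding $\chi$ to every $\hat S_j$ leaves $F$ unchanged and increases $\hat I_j(t)$ by
\[
 \int_t^K\frac{\chi(s)}{s^2}\,\dd s+\frac{\chi(K)}K\;\ge\;c\,(t\vee m)^{-1/2}.
\]
To check the inequality, put $t':=t\vee m$. If $t'\le K/8$, use $\chi(s)\ge\sqrt s/2$ on $[4t',8t']$. Otherwise use the second term.

For a suitable constant $C'$, the shift by $C'\gep\chi$ thus maps $\cE(-C_0\gep)$ into $\cE(C_0\gep)$. It acts only on the Gaussian part of the paths, and its squared Cameron--Martin norm is
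\[
 \nu\,(C'\gep)^2\int_m^K\frac{\dd s}{4s\,\hat\varsigma(s)^2}=O(\gep^2\log N).
\]
The density of the shifted law is therefore bounded in $L^2$, and it is at most $1+\sqrt\gep$ outside a negligible event. By the Cauchy--Schwarz inequality, that event gives a negligible contribution.
\end{proof}

Since $\cE(C_0\gep)\subseteq\cE(0)\subseteq\cE(-C_0\gep)$, the lemma and \eqref{eq:sandwich2} show that
\begin{equation}\label{eq:tohybrid}
 \bbE\big(\Psi^\circ\ind_{\{\Lambda\ge u\}}\big)=\big(1+O(\sqrt\gep)\big)\,\bbE\big(F\ind_{\cE(0)}\big)+\negl .
\end{equation}

\subsection{Factorization}
An integration by parts gives
\[
 \hat I_j(t)=\frac{\hat S_j(t)}t+V_j(t),\qquad V_j(t):=\int_{(t,K]}\frac{\dd\hat S_j(s)}s+\frac{\bar\Delta-\Delta_j}K .
\]
We examine the constraint $\hat I_j\ge0$ on each of the three intervals.

For $t\le m$ we have $\hat I_j(t)=I_j^-(t)+V_j(m)$, where
\[
 I^-_j(t):=\int_t^m\frac{\hat S_j(s)}{s^2}\,\dd s+\frac{\hat S_j(m)}m .
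\]
Put $x_j:=\hat S_j(m)/\sqrt m$ and $a_j:=-\sqrt m\,\inf_{t\le m}I_j^-(t)$. These depend only on the path on $[0,m]$, and the constraint there reads $\sqrt m\,V_j(m)\ge a_j$.

For $t\in[M,K]$ we have $\hat I_j(t)=\hat S_j(M)/t+I_j^+(t)$, where
\[
 I_j^+(t):=\int_t^K\frac{\hat S_j(s)-\hat S_j(M)}{s^2}\,\dd s+\frac{\bar\Delta}K .
\]
Put $y_j:=\sqrt M\,V_j(M)=\sqrt M\,I_j^+(M)$ and $b_j:=-M^{-1/2}\inf_{M\le t\le K}tI_j^+(t)$. Like $F$, these depend only on the increments after time $M$. The constraint on $[M,K]$ reads $\hat S_j(M)/\sqrt M\ge b_j$.

Finally, let $T:=\log(M/m)$ and condition on all the increments outside $(m,M]$. The processes
\[
 r\longmapsto\big(\hat S_j(t)/\sqrt t,\ \sqrt t\,V_j(t)\big),\qquad t=me^r,\quad 0\le r\le T,
\]
are then independent for different $j$. They have the law \eqref{eq:UZ}, with $x=x_j$ and $y=y_j$. We have obtained the exact formula
\[
 \bbE\big(F\ind_{\cE(0)}\big)=\bbE\Big(F\prod_{j=1}^\nu\Phi_T(x_j,a_j;y_j,b_j)\Big).
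\]

The variables $x_j$ have bounded moments of all orders, the $y_j$ are centered normal with bounded variance, and $F$ is bounded. Proposition~\ref{th:bulk} and independence therefore give
\begin{equation}\label{eq:fact}
 \bbE\big(F\ind_{\cE(0)}\big)=e^{-\nu\theta T}\big\{H^-(m)^\nu H^+(\delta)+O(e^{-\kappa T})\big\},
\end{equation}
where
\[
 H^-(m):=\bbE\,h^-(x_1,a_1),\qquad H^+(\delta):=\bbE\Big(F\prod_{j=1}^\nu h^+(y_j,b_j)\Big).
\]
As the notation indicates, $H^-$ depends on $m$ alone. By Brownian scaling, $H^+$ depends on $M$ and $N$ only through $\delta=M/N$.

Crude lower bounds are enough to absorb the error term. If $\hat S_1\ge0$ on $[0,m]$, then $x_1\ge0$ and $a_1\le0$. By Sparre Andersen's theorem this event has probability $\binom{2m}m4^{-m}$, whence
\[
 H^-(m)\ge c\,h^-(0,0)\,m^{-1/2}.
\]
Next suppose that, for every $j$, we have $\hat S_j-\hat S_j(M)\ge-\sqrt M$ on $[M,K]$ and $\Delta_j\in[\sqrt N,2\sqrt N]$. Then $F\ge c$ and $I_j^+(t)\ge-\sqrt M/t$, so that $y_j\ge-1$ and $b_j\le1$. By the reflection principle this event has probability at least $c\,\delta^{\nu/2}$, whence
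\[
 H^+(\delta)\ge c\,h^+(-1,1)^\nu\,\delta^{\nu/2}.
\]
By \eqref{eq:adm} we conclude that $H^-(m)^\nu H^+(\delta)\ge cN^{-4\beta}$, while $e^{-\kappa T}\le N^{-\kappa(1-4\beta)}\le N^{-9\beta}$. The error terms in \eqref{eq:tohybrid} and \eqref{eq:fact} are thus polynomially small relative to the main term. Since $e^T=\delta N/m$, we arrive at
\begin{equation}\label{eq:key}
 N^{\nu\theta}\,\bbE\big(\Psi^\circ\ind_{\{\Lambda\ge u\}}\big)
 =\big(m^\theta H^-(m)\big)^\nu\;\delta^{-\nu\theta}H^+(\delta)\;\big(1+O(N^{-c})\big),
\end{equation}
uniformly for $|u|\le N^{-3/5}$ and for $m,\delta$ satisfying \eqref{eq:adm}.

\subsection{Proof of Proposition~\ref{th:free}}
The left hand side of \eqref{eq:key} depends neither on $m$ nor on $\delta$. Given a large integer $m$, take $N:=m^{1/\beta}$ and $\delta:=N^{-\beta}$. Every integer $m'\in[m,m^2]$ is then allowed in \eqref{eq:adm}. Comparing \eqref{eq:key} for $m$ and for $m'$ gives
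\[
 \frac{(m')^\theta H^-(m')}{m^\theta H^-(m)}=1+O(m^{-c})\qquad\text{uniformly for }m\le m'\le m^2 .
\]
Iterate along $m,m^2,m^4,\dots$, and note that the errors add up to $O(m^{-c})$. It follows that $\log(m^\theta H^-(m))$ is a Cauchy sequence, and that
\[
 m^\theta H^-(m)=\mathtt H^-\big(1+O(m^{-c})\big)\qquad\text{for some }\mathtt H^-\in(0,\infty).
\]
In the same way, given a small $\delta$, take $N:=\delta^{-1/\beta}$ and $m:=\lceil N^\beta\rceil$, and compare $\delta$ with $\delta'\in[\delta^2,\delta]$. This yields
\[
 \delta^{-\nu\theta}H^+(\delta)=\mathtt H^+\big(1+O(\delta^c)\big)\qquad\text{for some }\mathtt H^+\in(0,\infty).
\]
Inserting these two relations in \eqref{eq:key} proves Proposition~\ref{th:free}, with $\mathtt C=(\mathtt H^-)^\nu\,\mathtt H^+$. The proof of Theorem~\ref{th:main} is complete.\qed

\appendix

\section{Proof of Proposition~\ref{th:bounds}}\label{ap:theta}

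For $a,b>0$ let $\rho_{a,b}(t)$ be the probability that the sum of two independent exponential variables, with rates $a$ and $b$, exceeds $|t|$. It is non-increasing in $a$, $b$ and $|t|$. On $[0,\infty)$ it solves
\begin{equation}\label{eq:ode}
 \rho''+(a+b)\rho'+ab\,\rho=0,\qquad\rho(0)=1,\quad\rho'(0)=0.
\end{equation}
It is the correlation function of $x$ in the stationary solution of
\begin{equation}\label{eq:osc}
 \dd x=v\,\dd t,\qquad \dd v=-\big((a+b)v+ab\,x\big)\dd t+\dd B .
\end{equation}
We have $\rho_*=\rho_{1/2,1/2}$. The function $\rho_{1/2,3/2}$ is the correlation of $e^{-3t/2}\int_0^{e^t}W(s)\,\dd s$. The persistence exponent of this process is the classical exponent $1/4$ of integrated Brownian motion, cf.~\cite{McK,Gol} and the survey~\cite{AS}. A linear change of time gives
\begin{equation}\label{eq:ibm}
 \theta(\rho_{a,3a})=a/2\qquad\text{for all }a>0 .
\end{equation}

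For $s\ge1$, write $\theta_s:=\theta(\rho_{a,b})$, where $a+b=s$ and $ab=1/4$. We use the three values
\[
 s_0:=1,\qquad s_1:=\frac2{\sqrt3},\qquad s_2:=\frac53 .
\]
Clearly $\theta_{s_0}=\theta$. The value $s_1$ corresponds to $a=1/(2\sqrt3)$ and $b=3a$, so $\theta_{s_1}=1/(4\sqrt3)$. The value $s_2$ corresponds to $\rho_{1/6,3/2}\le\rho_{1/6,1/2}$, so $\theta_{s_2}\ge1/12$ by \eqref{eq:ibm} and Slepian's inequality.

\subsection{The lower bound}
Let $\rho$ be the correlation function associated with $s_1$. By \eqref{eq:ode}, on $[0,\infty)$,
\[
 \big(e^{t/2}(\rho-\rho_*)\big)''=e^{t/2}(1-s_1)\rho'\ge0 .
\]
Since $\rho-\rho_*$ and its derivative vanish at $0$, we get $\rho\ge\rho_*$. Hence $\theta\ge\theta_{s_1}=1/(4\sqrt3)$.

\subsection{The upper bound}
Let $Q$ be the $\sigma$-finite law on $[0,T]$ of the undamped oscillator $\dd x=v\,\dd t$, $\dd v=-\frac x4\dd t+\dd B$, started from Lebesgue measure. Put $\mathsf e_t:=v_t^2+x_t^2/4$, so that $\dd\mathsf e_t=2v_t\,\dd B_t+\dd t$ under $Q$. For $a+b=s$ and $ab=1/4$, the invariant density of \eqref{eq:osc} is $c_s\exp(-s(v^2+x^2/4))$. By Girsanov's theorem, the stationary solution has density $c_se^{sT/2}\mathsf G_s$ with respect to $Q$, where
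\[
 \mathsf G_s:=\exp\Big(-\frac s2(\mathsf e_0+\mathsf e_T)-\frac{s^2}2\int_0^Tv_t^2\,\dd t\Big).
\]
We have $s_1^2=\frac{13}{16}s_0^2+\frac3{16}s_2^2$ and $s_1\ge\frac{13}{16}s_0+\frac3{16}s_2$. Therefore $\mathsf G_{s_1}\le\mathsf G_{s_0}^{13/16}\,\mathsf G_{s_2}^{3/16}$. Integrate this over $\{x\ge0\text{ on }[0,T]\}$, apply H\"older's inequality and let $T\to\infty$. The result is
\[
 \frac{s_1}2+\theta_{s_1}\ge\frac{13}{16}\Big(\frac{s_0}2+\theta_{s_0}\Big)+\frac3{16}\Big(\frac{s_2}2+\theta_{s_2}\Big).
\]
With the values found above, this gives $\frac5{4\sqrt3}\ge\frac{13}{16}\big(\frac12+\theta\big)+\frac{11}{64}$, that is, $\theta\le\frac{20}{13\sqrt3}-\frac{37}{52}$.\qed

\end{document}
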